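\documentclass[11pt]{article}
\usepackage{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\A}{\mathbf{A}_k}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\coker}{coker}

\title{Finite descent and failures of the Hasse principle beyond the Brauer--Manin obstruction}
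\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Varieties over a number field which have a non-empty Brauer--Manin set but no rational point have long been expected to be common. We prove a quantitative form of this expectation. Let $Q$ be any smooth projective variety of dimension at least $3$ with a rational point, trivial Albanese variety and non-abelian geometric fundamental group. Then a positive proportion of the hypersurface sections of $Q$ of each large degree are such varieties. We also show that every non-trivial finite group is the geometric fundamental group of a surface of this kind, and we determine all implications between the descent obstructions attached to classes of finite groups. In particular, solvable covers do not suffice.
\end{abstract}

\noindent\textbf{Keywords}: Hasse principle, Brauer--Manin obstruction, Finite descent, Fundamental group\\
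\textbf{Mathematics Subject Classification}: 14G12, 11G35, 14F22

\tableofcontents

\section*{Introduction}

Let $k$ be a number field with algebraic closure $\ov k$, Galois group $\Gamma:=\Gal(\ov k/k)$ and ring of ad\`eles $\A$. We call a variety $X$ over $k$ \emph{nice} if it is smooth, projective and geometrically integral, and we write $\ov X$ for its base change to $\ov k$. The reciprocity law of class field theory gives rise to the Brauer--Manin set, which satisfies
$$X(k)\subseteq X(\A)^{\Br}\subseteq X(\A).$$
We say that $X$ \emph{lies beyond the Brauer--Manin obstruction} if $X(k)=\emptyset$ and $X(\A)^{\Br}\neq\emptyset$. It is an old expectation, recalled at the beginning of \cite{CTPS}, that such varieties occur frequently.

The first unconditional example was a bielliptic surface found by Skorobogatov \cite{Sk1}. It is explained by descent along a finite non-abelian cover \cite{HSk}. There is also an Enriques surface \cite{BBMPV}, and there are varieties with infinite fundamental group which escape even the \'etale Brauer--Manin obstruction \cite{Po2,HpS,CTPS,Sm}. Simply connected examples exist if one assumes conjectures of Lang \cite{SW,Po1}. All of these come from special constructions. Families in which a positive proportion of members violate the Hasse principle are known \cite{BGW,Ro}, but there the Brauer--Manin obstruction is responsible.

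Our first result shows that the phenomenon has positive density under very mild hypotheses. Hypersurfaces of a given degree are ordered by the height of their coefficient vector, and \emph{positive proportion} means positive lower density.

\begin{theorem}[Theorem \ref{thmA}]
Let $Q\subseteq\PP^N_k$ be a nice variety of dimension at least $3$ such that $Q(k)\neq\emptyset$, $H^1(Q,\cO_Q)=0$, and $\pi_1(\ov Q)$ is not abelian. For every sufficiently large $d$, a positive proportion of the hypersurfaces of degree $d$ meet $Q$ in a nice variety which lies beyond the Brauer--Manin obstruction.
\end{theorem}

No assumption is made on the Brauer group of $Q$. A variant of the argument covers abelian groups as well.

\begin{theorem}[Theorem \ref{thmB}]
For every number field $k$ and every finite group $G\neq1$, there is a nice surface $X$ over $k$ with $\pi_1(\ov X)\cong G$ which lies beyond the Brauer--Manin obstruction.
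\end{theorem}

The trivial group is not accessible by our method. It is the only finite group left, whereas the examples quoted above realize only $\Z/2$ unconditionally.

One may also ask which finite groups are really needed for descent. Let $\cA$ be a class of finite groups closed under subgroups, quotients and finite products. Descent along torsors under groups in $\cA$ defines a set $X(\A)^{\cA}$. Applying the Brauer--Manin obstruction to these torsors defines a smaller set $X(\A)^{\cA,\Br}$ (Definition \ref{defclass}). Let $\cA^+$ be the class of extensions of groups in $\cA$ with abelian kernel.

\begin{theorem}[Theorem \ref{thmC}]
Let $\cA$ and $\cB$ be two such classes. Each of the following implications holds for all nice varieties $X$ over $k$ if and only if the condition next to it is satisfied:
\begin{align*}
X(\A)^{\cA}\neq\emptyset&\ \Longrightarrow\ X(\A)^{\cB}\neq\emptyset &&(\cB\subseteq\cA),\\
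X(\A)^{\cA,\Br}\neq\emptyset&\ \Longrightarrow\ X(\A)^{\cB}\neq\emptyset &&(\cB\subseteq\cA^+),\\
X(\A)^{\cA,\Br}\neq\emptyset&\ \Longrightarrow\ X(\A)^{\cB,\Br}\neq\emptyset &&(\cB\subseteq\cA).
\end{align*}
\end{theorem}

The closest earlier work concerns weak approximation. Harari \cite{Ha} discovered that a non-abelian fundamental group prevents $Q(k)$ from being dense in $Q(\A)^{\Br}$, under hypotheses such as $H^1(Q,\cO_Q)=H^2(Q,\cO_Q)=0$. Stoll \cite{St} deduced from Harari's argument that the finite descent set can be strictly smaller than its solvable analogue. These results do not produce varieties without rational points.

Our proofs combine Harari's argument with an idea which Poonen \cite{Po1} used in his conditional construction: one cuts a variety by a hypersurface which avoids its rational points but retains local points. Harari's argument provides a place $w$ and an open subset $\Omega_w\subseteq Q(k_w)$ which is excluded by descent. We look for sections all of whose $k_w$-points lie in $\Omega_w$. The main work is to show that many of them have a non-empty Brauer--Manin set. For this we use the monodromy of the family of sections, a theorem of Bright and Newton \cite{BN}, and an argument from $p$-adic Hodge theory which is given in the Appendix.

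\section{Descent obstructions and classes of groups}

All torsors are right torsors under finite $k$-group schemes, and a finite group is regarded as a constant group scheme. Let $X$ be nice and let $f\colon Y\to X$ be a torsor under $G$. For a cocycle $\sigma$ of $\Gamma$ with values in $G(\ov k)$, we write $f^\sigma\colon Y^\sigma\to X$ for the twist. A point $x\in X(k_v)$ lifts to $Y^\sigma(k_v)$ if and only if the fibre $Y_x$ and $\sigma$ have the same class in $H^1(k_v,G)$. Put
$$X(\A)^f:=\bigcup_{\sigma\in H^1(k,G)}f^\sigma\big(Y^\sigma(\A)\big),\qquad X(\A)^{f,\Br}:=\bigcup_{\sigma\in H^1(k,G)}f^\sigma\big(Y^\sigma(\A)^{\Br}\big).$$
Both sets contain $X(k)$.

\begin{definition}\label{defclass}
A \emph{class} is a non-empty class of finite groups closed under isomorphisms, subgroups, quotients and finite products. For a class $\cA$, we put
$$X(\A)^{\cA}:=\bigcap_f X(\A)^f,\qquad X(\A)^{\cA,\Br}:=\bigcap_f X(\A)^{f,\Br},$$
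where $f$ runs through the torsors over $X$ under group schemes $G$ with $G(\ov k)\in\cA$. For a finite group $G$, we denote by $G^{\cA}$ the smallest normal subgroup with quotient in $\cA$. Thus $G\in\cA^+$ if and only if $G^{\cA}$ is abelian.
\end{definition}

We shall use three standard facts.

\begin{itemize}
\item[(D1)] For a torsor $Y\to X$ over a nice variety, only finitely many classes $\sigma$ satisfy $Y^\sigma(\A)\neq\emptyset$ (\cite{Sk2}, Proposition 5.3.2).

\item[(D2)] Let $Z$ be nice, let $z\in Z(\A)^{\Br}$, and let $A$ be a finite commutative $k$-group scheme. Every element of $H^1(\ov Z,A)^\Gamma$ is the geometric class of a torsor over $Z$ to which $z$ lifts (\cite{Sk2}, Theorem 6.1.2). By the Hochschild--Serre sequence, it follows that $H^2(k,A)\to H^2(Z,A)$ is injective and that $z$ lifts to a twist of every $A$-torsor over $Z$.

\item[(D3)] Let $\mathcal Y\to\mathcal V$ be a torsor under a finite group $G$, where $\mathcal V$ is smooth of finite type over a ring of $S$-integers and the generic fibre of $\mathcal Y$ is geometrically integral of positive dimension. Let $g\in G$. For almost all places $v$, some point of $\mathcal V(\F_v)$ has Frobenius conjugate to $g$ (\cite{Ek}, Lemma 1.2).
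\end{itemize}

\begin{lemma}\label{dominate}
Let $X'\to X$ be a finite \'etale morphism of nice varieties. Suppose that every continuous homomorphism from $\pi_1(\ov X)$ to a group in $\cA$ is trivial on $\pi_1(\ov{X'})$. Then $X'(\A)$ maps into $X(\A)^{\cA}$, and $X'(\A)^{\Br}$ maps into $X(\A)^{\cA,\Br}$.
\end{lemma}

\begin{proof}
We argue as in \cite{St}, Lemma 5.6. Let $Y\to X$ be a torsor under $G$, where $G(\ov k)\in\cA$. It becomes trivial over $\ov{X'}$. Hence the $\ov X$-morphisms $\ov{X'}\to\ov Y$ form a principal homogeneous space under $G(\ov k)$ with a compatible action of $\Gamma$. Twisting by a cocycle $\sigma$ of this space, we obtain an $X$-morphism $X'\to Y^\sigma$. Both claims follow by functoriality.
\end{proof}

The next lemma is the only inclusion in Theorem \ref{thmC} which is not immediate from the definitions. Its proof is modelled on Demarche's argument in \cite{Dem}; for the first step, compare \cite{LX}.

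\begin{lemma}\label{inclusion}
For every nice $X$ and every class $\cA$, we have $X(\A)^{\cA,\Br}\subseteq X(\A)^{\cA^+}$.
\end{lemma}

\begin{proof}
Let $x\in X(\A)^{\cA,\Br}$, and let $Y\to X$ be a torsor under $G$ with $G(\ov k)\in\cA^+$. The abelian subgroup $G(\ov k)^{\cA}$ is characteristic, so it defines a normal subgroup scheme $A\subseteq G$. Put $Y_0:=Y/A$. Then $x$ lifts to a point $y\in Y_0^\sigma(\A)^{\Br}$ for some cocycle $\sigma$ with values in $G/A$.

We first pass to a component. Fix a finite place $v_0$. Let $Z$ be the connected component of $Y_0^\sigma$ containing $y_{v_0}$, and let $L$ be its field of constants. Each $y_v$ which lies on $Z$ determines one place of $L$ above $v$, of local degree $1$. We call these places \emph{marked}, and we write $u_0$ for the one above $v_0$. Let $u\neq u_0$ be a non-complex place of $L$. Take the element of $\Br L$ with invariant $1/2$ at $u_0$ and $u$ and invariant $0$ elsewhere, and extend it by zero to the other components. Since it is orthogonal to $y$, the place $u$ is marked.

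It follows that $L=k$, and that $y_v$ lies on $Z$ for all non-complex $v$. At the complex places we replace $y_v$ by a point of $Z$ above $x_v$. Then $Z$ is nice and $y\in Z(\A)^{\Br}$.

Let $P$ be the $G/A$-torsor over $k$ defined by $\sigma$. The gerbe of its liftings to a $G$-torsor has a class $\eta\in H^2(k,A^\sigma)$, and its formation commutes with base change (\cite{Gi}, Chapter IV). The map $Z\to Y_0^\sigma$ identifies $P\times_kZ$ with $Y_0\times_XZ$, which lifts to $Y\times_XZ$. So $\eta$ vanishes over $Z$, and $\eta=0$ by (D2). Thus $\sigma$ lifts to a cocycle $\tau$ with values in $G$, and $Y^\tau\to Y_0^\sigma$ is a torsor under $A^\tau$. By (D2), the point $y$ lifts to a twist of this torsor. Such a twist is also a twist of $Y\to X$.
\end{proof}

The following is the mechanism found by Harari \cite{Ha}.

\begin{lemma}\label{excluded}
Let $f\colon W\to Q$ be a torsor under $G$, with $W$ and $Q$ nice of positive dimension. Let $H\subseteq G$ be a non-trivial subgroup scheme. For infinitely many finite places $w$, the open set $\Omega_w:=Q(k_w)\setminus f(W(k_w))$ has the following properties:
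\begin{itemize}
\item[(i)] it meets the image of $(W/H)(k_w)$;
\item[(ii)] no element of $Q(\A)^f$ has its $w$-component in $\Omega_w$.
\end{itemize}
\end{lemma}

\begin{proof}
By (D1), there is a finite extension $K/k$ over which $G$ is constant and all classes $\sigma$ with $W^\sigma(\A)\neq\emptyset$ are trivial. Property (ii) holds for every $w$ which splits completely in $K$.

Apply (D3) over $K$ to the torsor $W\to W/H$ and to an element $h\neq1$ of $H(K)$, and lift the resulting point by Hensel's lemma. For almost all $w$ as above, we obtain a point of $(W/H)(k_w)$ whose fibre is given by a non-trivial homomorphism $\Gal(\ov k_w/k_w)\to H(K)$. The fibre of $f$ over its image in $Q$ is given by the same homomorphism, viewed with values in $G(K)$. This fibre has no $k_w$-point, which proves (i).
\end{proof}

\section{Hypersurface sections}

In this section, $Q\subseteq\PP^N_k$ is a nice variety of dimension $n\geq3$. If $X\subseteq Q$ is a smooth ample divisor, then $X$ is nice and $\pi_1(\ov X)\cong\pi_1(\ov Q)$ by the Lefschetz theorem. We begin by comparing Brauer groups. Write $\mu:=\Q/\Z(1)$ and
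$$M(X):=\coker\big(H^2(\ov Q,\mu)\to H^2(\ov X,\mu)\big).$$

\begin{lemma}\label{lefschetz}
Let $X\subseteq Q$ be a smooth ample divisor. If $M(X)^\Gamma=0$, then $\Br Q\to\Br X$ is surjective. This is always the case if $n\geq4$.
\end{lemma}

\begin{proof}
Let $j\colon U\to Q$ be the complement of $X$. Since $U$ is smooth and affine, we have $H^i_c(\ov U,\mu)=0$ for $i<n$. The group $M(X)$ embeds into $H^3_c(\ov U,\mu)$, which gives the last assertion. The Hochschild--Serre sequence shows that $H^3(Q,j_!\mu)$ also embeds into $H^3_c(\ov U,\mu)$. Under this embedding, the boundary of a class in $H^2(X,\mu)$ becomes an element of $M(X)^\Gamma$. If this group is zero, then $H^2(Q,\mu)\to H^2(X,\mu)$ is surjective. Finally, $H^2(X,\mu)$ surjects onto $\Br X$.
\end{proof}

Let $P_d$ be the projective space of forms of degree $d$ on $\PP^N$. For $F\in P_d$, put $X_F:=Q\cap\{F=0\}$. Let $P_d^\circ$ be the open set where $X_F$ is a smooth divisor. The complement of the closure of $P_d\setminus P_d^\circ$ in projective space over $\cO_k$ is a model of $P_d^\circ$, which we denote by the same symbol. Away from finitely many places, the family of the $X_F$ is smooth and proper over this model. The next lemma is only needed in order to obtain surfaces.

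\begin{lemma}\label{surfaces}
Let $n=3$ and $d\geq3$. For infinitely many finite places $u$, there are a point $F_0\in P_d^\circ(\F_u)$ and a thin subset $\Theta\subseteq P_d(k)$ with the following property. If $F\in P_d(k)\setminus\Theta$ reduces to $F_0$, then $\Br Q\to\Br X_F$ is surjective.
\end{lemma}

\begin{proof}
Fix an embedding $\ov k\subseteq\C$ and a smooth member $X$, and put
$$\Lambda:=\ker\big(H_2(X(\C),\Z)\to H_2(Q(\C),\Z)\big).$$
Then $M(X)\cong\Hom(\Lambda,\Q/\Z)$, compatibly with the monodromy action of $\pi_1(P_d^\circ(\C))$. We recall the following from Lefschetz theory (\cite{Vo}, Chapters 2 and 3). The group $\Lambda$ is generated by the vanishing cycles, and these form a single orbit up to sign. For each vanishing cycle $\delta$, the reflection $s_\delta(x)=x+\langle x,\delta\rangle\delta$ lies in the monodromy group. The intersection form is non-degenerate on $\Lambda_\Q$.

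\emph{Step 1: The monodromy group has no non-zero invariants in $M(X)$.} Forms of degree $d\geq3$ realize all $3$-jets at a point of $Q$, so some member has a singularity of type $A_2$. Perturbing it by constant and linear terms produces two vanishing cycles with $\langle\delta',\delta\rangle=\pm1$. If $\varphi\in\Hom(\Lambda,\Q/\Z)$ is invariant, the equality $\varphi(s_\delta\delta')=\varphi(\delta')$ gives $\varphi(\delta)=0$. Hence $\varphi$ vanishes on the orbit of $\delta$, and so $\varphi=0$.

\emph{Step 2: Some element $\gamma$ of the monodromy group has no non-zero fixed vector in $\Lambda_\Q$.} Choose vanishing cycles $\delta_1,\dots,\delta_m$ forming a basis of $\Lambda_\Q$, and put $\gamma:=s_{\delta_1}\cdots s_{\delta_m}$. If $\gamma x=x$, then
$$s_{\delta_1}x-x=s_{\delta_2}\cdots s_{\delta_m}x-x.$$
The left side is a multiple of $\delta_1$, and the right side lies in the span of the other $\delta_i$. So both sides vanish. By induction, $\langle x,\delta_i\rangle=0$ for all $i$, and therefore $x=0$.

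\emph{Step 3: Almost all primes.} For each prime $\ell$, the groups $M(X_F)[\ell]$ are the stalks of a finite locally constant sheaf $\mathcal M_\ell$ on $P_d^\circ$. Choose a prime $\ell_0$ which does not divide $|\Lambda_{\mathrm{tors}}|\cdot\det(\gamma-1\mid\Lambda_\Q)$. Then $\gamma$ has no non-zero fixed vector in $M(X)[\ell_0]$. Over some finite extension $K/k$, the sheaf $\mathcal M_{\ell_0}$ is trivialized by a geometrically connected Galois cover whose group is its geometric monodromy group. By (D3), for almost all places $u\nmid\ell_0$ which split completely in $K$, there is a point $F_0\in P_d^\circ(\F_u)$ whose Frobenius acts on $\mathcal M_{\ell_0}$ as a conjugate of $\gamma$.

Let $F\in P_d(k)$ reduce to $F_0$, and let $\ell$ be prime to $u$. By smooth proper base change, the representation
$$V_\ell:=\coker\big(H^2(\ov Q,\Q_\ell(1))\hookrightarrow H^2(\ov X_F,\Q_\ell(1))\big)$$
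is unramified at $u$. By \cite{De}, the characteristic polynomial $\chi$ of Frobenius on $V_\ell$ has rational coefficients and depends only on $F_0$. If $\ell\nmid|\Lambda_{\mathrm{tors}}|$, then $M(X_F)[\ell]$ is the reduction of a stable lattice in $V_\ell$, namely of the Tate module of $M(X_F)$. Taking $\ell=\ell_0$, we find that $\chi(1)\neq0$. Hence there is a finite set $\Sigma$ of primes, independent of $F$, such that Frobenius has no non-zero fixed vector in $M(X_F)[\ell]$ for $\ell\notin\Sigma$.

\emph{Step 4: The remaining primes.} By Hilbert's irreducibility theorem, there is a thin set $\Theta$ such that, for $F\notin\Theta$ and $\ell\in\Sigma$, the group $\Gamma$ acts on $M(X_F)[\ell]$ through the full monodromy group of $\mathcal M_\ell$. By Step 1 it has no non-zero invariants. Together with Step 3, this shows that the torsion group $M(X_F)^\Gamma$ is zero, and Lemma \ref{lefschetz} applies.
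\end{proof}

We shall use Ekedahl's sieve in the following form (\cite{BBL}, Section 3). Let $B\subseteq\PP^r_k$ be closed of codimension at least $2$. For each place $v$, let $E_v\subseteq\PP^r(k_v)$ be a non-empty open set. Suppose that, for almost all $v$, the set $E_v$ contains every point whose reduction lies outside the closure of $B$. Then a positive proportion of the points of $\PP^r(k)$ lie in all the $E_v$. Recall also that thin subsets of $\PP^r(k)$ have density zero (\cite{Se2}, Chapter 13).

\begin{proposition}\label{cutting}
Let $\rho\colon Q'\to Q$ be finite \'etale with $Q'$ nice. For each place $v$, let $U_v\subseteq Q'(k_v)$ be a non-empty open set, equal to $Q'(k_v)$ for almost all $v$. Let $T$ be a finite set of finite places, and for $w\in T$ let $\Omega_w\subseteq Q(k_w)$ be an open set which meets $\rho(U_w)$. For every sufficiently large $d$, a positive proportion of all $F\in P_d(k)$ have the following properties:
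\begin{itemize}
\item[(i)] $X_F$ and $X'_F:=\rho^{-1}(X_F)$ are nice of dimension $n-1$;
\item[(ii)] $X'_F(k_v)\cap U_v\neq\emptyset$ for all $v$;
\item[(iii)] $X_F(k_w)\subseteq\Omega_w$ for all $w\in T$;
\item[(iv)] $\Br Q\to\Br X_F$ is surjective.
\end{itemize}
\end{proposition}

\begin{proof}
Let $E_v\subseteq P_d(k_v)$ be the set of forms $F$ such that $\rho^*F$ has a zero in $U_v$ at which its differential is non-zero. For $v\in T$, we require in addition that (iii) hold. These sets are open, by the implicit function theorem and the compactness of $Q(k_w)\setminus\Omega_w$. They are clearly non-empty for $v\notin T$.

Let $w\in T$, let $\pi$ be a uniformizer of $k_w$, and choose $x\in\Omega_w\cap\rho(U_w)$. Choose coordinates on $\PP^N_{k_w}$ such that $x=(1:0:\dots:0)$. After rescaling $x_1,\dots,x_N$, every point of $Q(k_w)$ with the same reduction in $\PP^N(\F_w)$ as $x$ lies in $\Omega_w$. For all large $d$, there is a form of degree $d$ over $\F_w$ whose only zero in the finite set $\PP^N(\F_w)$ is the reduction of $x$. Lift it to a form $F$ with $F(x)=0$. Adding $\pi x_0^{d-1}x_i$ for a suitable $i\geq1$ if necessary, we can ensure that the differential of $F|_Q$ at $x$ is non-zero. Then $F\in E_w$.

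Next we verify the hypothesis of the sieve. Put $r:=\dim P_d$. The pairs $(x,F)$ such that $F|_Q$ vanishes to order at least $2$ at $x$ form a projective bundle over $Q$, of total dimension $r-1$. Hence the closed set $B$ of forms for which there are infinitely many such $x$ has dimension at most $r-2$. For a geometric point $F\notin B$, the scheme $X'_F$ is an ample divisor of dimension at least $2$ with finitely many singular points. It is connected, and it is normal by Serre's criterion, so it is integral.

By constructibility, the same conclusion holds modulo almost all $v$, outside the closure of $B$. The Lang--Weil estimates are uniform in this family. So for almost all $v$ these fibres have smooth $\F_v$-points, and such points lift by Hensel's lemma. Thus, for almost all $v$, the set $E_v$ contains every form whose reduction lies outside the closure of $B$.

If $n=3$, we choose such a place $u\notin T$ to which Lemma \ref{surfaces} applies, and we replace $E_u$ by its subset of forms reducing to $F_0$. The sieve now yields a positive proportion of forms satisfying (ii) and (iii). We discard those outside $P_d^\circ$ and, if $n=3$, those in $\Theta$. The remaining forms satisfy (i), and they satisfy (iv) by Lemmas \ref{lefschetz} and \ref{surfaces}.
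\end{proof}

\section{Adelic points near a rational point}

In order to apply Proposition \ref{cutting}, we need sets $U_v$ on which all Brauer classes are constant simultaneously. Since we do not assume the transcendental Brauer group to be finite, this does not follow from continuity and good reduction. We shall use the following theorem of Bright and Newton (\cite{BN}, Theorem D). If $V$ is nice and $\Pic\ov V$ is finitely generated and torsion-free, then there is a finite set of places outside which every element of $\Br V$ is constant on $V(k_v)$. The hypothesis holds if $\ov V$ is simply connected. The Picard groups of our varieties may have torsion, and we get around this by passing to the Hilbert square.

\begin{proposition}\label{neighbourhood}
Let $Q$ be a nice variety of dimension at least $2$ with $H^1(Q,\cO_Q)=0$. Let $\rho\colon Q'\to Q$ be finite \'etale with $Q'$ nice, and suppose that $\pi_1(\ov{Q'})$ maps trivially to $\pi_1(\ov Q)^{\mathrm{ab}}$. Let $b'\in Q'(k)$ and $b:=\rho(b')$. Then there are open neighbourhoods $U_v\subseteq Q'(k_v)$ of $b'$, equal to $Q'(k_v)$ for almost all $v$, such that
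$$\alpha(\rho(y))=\alpha(b)\quad\text{in }\Br k_v$$
for all places $v$, all $y\in U_v$ and all $\alpha\in\Br Q$. In particular, $\rho(\prod_vU_v)\subseteq Q(\A)^{\Br}$.
\end{proposition}

\begin{proof}
For each individual place, a suitable neighbourhood exists. At an archimedean place we take the connected component of $b'$, and at a finite place we use Proposition \ref{local} of the Appendix. It remains to show that $U_v=Q'(k_v)$ works for almost all $v$.

Let $R$ be the blow-up of $Q\times Q$ along the diagonal, and let $\iota$ be the involution which exchanges the factors. The Hilbert square $S:=R/\iota$ is nice, and $q\colon R\to S$ is a finite flat ramified double cover. Choose as base point a fixed point of $\iota$. We have $\pi_1(\ov R)=\pi_1(\ov Q)^2$. This group surjects onto $\pi_1(\ov S)$, since $q$ factors through no non-trivial connected \'etale cover. As $q\circ\iota=q$, the elements $(g,1)$ and $(1,g)$ have the same image. Since the two factors commute, $\pi_1(\ov S)$ is an abelian quotient of $\pi_1(\ov Q)$. It is finite because $H^1(Q,\cO_Q)=0$.

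Put $V:=Q'\setminus\rho^{-1}(b)$, and consider the morphism
$$h\colon V\to Q\setminus\{b\}\to S,\qquad y\mapsto\{\rho(y),b\}.$$
Removing finitely many points does not change the fundamental groups of $\ov Q$ and $\ov{Q'}$. By our hypothesis, $h$ is therefore trivial on $\pi_1(\ov V)$. So the image of $\pi_1(V)$ in $\pi_1(S)$ is an open subgroup which maps isomorphically onto $\Gamma$. It corresponds to a finite \'etale cover $\widetilde S\to S$ through which $h$ factors, and $\widetilde S$ is nice and geometrically simply connected.

Let $v$ lie outside the finite set which the theorem of Bright and Newton attaches to $\widetilde S$. For $\alpha\in\Br Q$, let $\beta\in\Br S$ be the corestriction along $q$ of the pullback of $\alpha$ by the first projection. Corestriction commutes with base change (\cite{CTS}, Section 3.8), so
$$\beta(h(y))=\alpha(\rho(y))+\alpha(b)\qquad\text{for }y\in V(k_v).$$
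The left side does not depend on $y$. Hence $\rho^*\alpha$ is constant on $V(k_v)$. This set is dense in $Q'(k_v)$, so by continuity $\rho^*\alpha$ is constant on $Q'(k_v)$, with value $\alpha(b)$. The last assertion follows from the reciprocity law.
\end{proof}

\section{Counterexamples to the Hasse principle}

\begin{lemma}\label{setup}
Let $Q$ be nice with $Q(k)\neq\emptyset$, $H^1(Q,\cO_Q)=0$ and $\pi_1(\ov Q)$ non-abelian. Then there are a torsor $f\colon W\to Q$, a cover $\rho\colon Q'\to Q$ with sets $U_v$ as in Proposition \ref{neighbourhood}, a finite place $w$, and an open set $\Omega_w\subseteq Q(k_w)$ meeting $\rho(U_w)$, such that no element of $Q(\A)^f$ has its $w$-component in $\Omega_w$.
\end{lemma}

\begin{proof}
The hypotheses force $\dim Q\geq2$. The group $\pi_1(\ov Q)$ is topologically finitely generated and has finite abelianization. So it has an open characteristic subgroup which is contained in the closed commutator subgroup and has a non-abelian quotient. Together with the image of the section $\Gamma\to\pi_1(Q)$ defined by a rational point, this subgroup generates an open subgroup of $\pi_1(Q)$. The corresponding cover $f\colon W\to Q$ is a torsor under a non-commutative group scheme $G$, and $W$ is nice and has a rational point.

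Put $H:=[G,G]$ and $Q':=W/H$. Then $\ov{Q'}$ is the maximal abelian \'etale cover of $\ov Q$, so Proposition \ref{neighbourhood} applies. Now choose $w$ as in Lemma \ref{excluded}, subject to $U_w=Q'(k_w)$.
\end{proof}

This already extends Harari's theorem to varieties with $H^2(Q,\cO_Q)\neq0$.

\begin{corollary}
For $Q$ as in Lemma \ref{setup}, the set $Q(k)$ is not dense in $Q(\A)^{\Br}$.
\end{corollary}

\begin{proof}
The open condition $x_w\in\Omega_w$ is satisfied by a point of $\rho(\prod_vU_v)$, but by no rational point.
\end{proof}

\begin{theorem}\label{thmA}
Let $Q\subseteq\PP^N_k$ be a nice variety of dimension at least $3$ such that $Q(k)\neq\emptyset$, $H^1(Q,\cO_Q)=0$, and $\pi_1(\ov Q)$ is not abelian. For every sufficiently large $d$ and a positive proportion of all $F\in P_d(k)$, the variety $X_F$ is nice, $X_F(\A)^{\Br}\neq\emptyset$, and $X_F(k)=\emptyset$. The absence of rational points is explained by a single torsor over $Q$.
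\end{theorem}

\begin{proof}
Apply Proposition \ref{cutting} to the data of Lemma \ref{setup}, with $T=\{w\}$. By (ii), the variety $X_F$ has an adelic point in $\rho(\prod_vU_v)$. This point is orthogonal to $\Br Q$, and hence to $\Br X_F$ by (iv). By (iii), no adelic point of $X_F$ lies in $Q(\A)^f$. In particular, $X_F(k)=\emptyset$.
\end{proof}

To realize a given finite group $G\neq1$, we use the construction of Godeaux and Serre \cite{Se1}. For each $n\geq3$, there is a smooth complete intersection $Y$ of dimension $n$ over $k$ which carries a free action of $G$ and has a rational point. Indeed, let $G$ act on $\PP:=\PP(k[G]^{n+1})$. The locus where the action is not free has codimension greater than $n$. Embed $\PP/G$ by invariant forms, and choose a rational point of $\PP$ outside this locus. By Bertini's theorem, we may take for $Y$ the preimage of a general $n$-dimensional linear section through the image of that point. By the Lefschetz theorems, $\ov Y$ is simply connected, $\Pic\ov Y=\Z$ and $\Br\ov Y=0$.

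\medskip
\noindent\textbf{Example.} Let $G=\mathrm{SL}_2(\F_5)$, $n=3$ and $Q=Y/G$. Since $G$ is perfect and has trivial Schur multiplier, the Hochschild--Serre sequence of $\ov Y\to\ov Q$ gives $\Pic\ov Q\cong\Z$ and $\Br\ov Q=0$. Hence $\Br Q=\Br k$. The proof of Theorem \ref{thmA} shows that a positive proportion of the surfaces $X_F$ violate the Hasse principle although $\Br X_F=\Br k$. By Lemma \ref{dominate}, the Brauer--Manin obstruction applied to all solvable torsors does not exclude a single adelic point of these surfaces.
\medskip

We need one more input (\cite{BPP}, Theorem 7.1). There are a nice conic bundle surface $Z\to\PP^1_k$, a place $v_1$, and a subgroup $B\cong(\Z/2)^2$ of $\Br Z$ mapping isomorphically onto $\Br Z/\Br k$, with the following property. The image of the evaluation map
$$Z(k_v)\to\widehat B:=\Hom(B,\Q/\Z)$$
is $\widehat B\setminus\{0\}$ for $v=v_1$, and it is $\{0\}$ for all other $v$. In particular, $Z(\A)\neq\emptyset$ and $Z(\A)^{\Br}=\emptyset$.

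\begin{proposition}\label{examples}
Let $G$ be a finite group and let $H\neq1$ be a normal subgroup. In each of the following cases there is a $G$-torsor $f\colon W\to X$ of nice varieties, with $\ov W$ simply connected, which has the stated properties. We write $X_H:=W/H$.
\begin{itemize}
\item[(a)] $\dim X=2$, $X_H(\A)\neq\emptyset$ and $X(\A)^f=\emptyset$.
\item[(b)] If $H$ is not abelian: $\dim X=3$, $X_H(\A)^{\Br}\neq\emptyset$ and $X(\A)^f=\emptyset$.
\item[(c)] $\dim X=3$, $X_H(\A)^{\Br}\neq\emptyset$ and $X(\A)^{f,\Br}=\emptyset$.
\end{itemize}
If $H=G$, one can take $\dim X=2$ in (c).
\end{proposition}

\begin{proof}
In each case $X$ is obtained by cutting a free quotient of a geometrically simply connected variety by hypersurfaces, and $W$ is the preimage of $X$. So $\ov W$ is simply connected.

(a) Take $Y$ of dimension $3$, and put $Q=Y/G$, $Q'=Y/H$ and $U_v=Q'(k_v)$. Choose $w$ and $\Omega_w$ by Lemma \ref{excluded}, and apply Proposition \ref{cutting} with $T=\{w\}$.

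(b) Take $Y$ of dimension $4$, and put $Q=Y/G$ and $Q'=Y/[H,H]$. Let the sets $U_v$ be given by Proposition \ref{neighbourhood} for the cover $Q'\to Y/H$. Choose $w$ and $\Omega_w$ by Lemma \ref{excluded} for the subgroup $[H,H]$, subject to $U_w=Q'(k_w)$. Proposition \ref{cutting} gives a threefold $X$ with $X(\A)^f=\emptyset$ such that $X_H$ has an adelic point orthogonal to $\Br(Y/H)$. Since $X_H$ is a smooth ample divisor on the fourfold $Y/H$, this point lies in $X_H(\A)^{\Br}$ by Lemma \ref{lefschetz}.

(c) Take $Y$ of dimension $3$, and put
$$W_0:=Y\times\prod_{g\in G}Z.$$
Let $G$ act on $Y$ as before and on the product by permuting the factors. This action is free. As $\ov Z$ is rational, $\ov W_0$ is simply connected, $\Br\ov W_0=0$, and $\Pic\ov W_0=\Z\oplus\bigoplus_g\Pic\ov Z$. Since $H^1(k,\Pic\ov Z)\cong B$, we obtain
$$\Br W_0=\Br k\oplus\bigoplus_{g\in G}B,$$
where $G$ permutes the copies of $B$. Moreover, $W_0(\A)^{\Br}=\emptyset$, because $W_0$ maps to $Z$.

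In $\widehat B$, twice any element is zero, and so is the sum of the three non-zero elements. As $|H|\geq2$, we can therefore choose a function $\varphi\colon G\to\widehat B\setminus\{0\}$ whose sum over each $H$-orbit is zero. Let $U_{v_1}\subseteq W_0(k_{v_1})$ be the non-empty open set of points whose $g$-th coordinate evaluates to $\varphi(g)$ for every $g$. Put $U_v:=W_0(k_v)$ for $v\neq v_1$. Every point of $\prod_vU_v$ is orthogonal to the $H$-invariant elements of $\Br W_0$. So its image lies in $(W_0/H)(\A)^{\Br}$.

By (D1), only finitely many non-trivial classes $\sigma\in H^1(k,G)$ satisfy $W_0^\sigma(\A)\neq\emptyset$. Each is represented by a non-trivial homomorphism $\Gamma\to G$. By Chebotarev's theorem, there is a finite set $T$ of finite places such that each of them is non-trivial at some $w\in T$. For $w\in T$, let $\Omega_w$ be the image of $W_0(k_w)$ in $(W_0/G)(k_w)$, which is open.

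Apply Proposition \ref{cutting} to $W_0\to W_0/G$ and these data. Then apply it repeatedly to the resulting section, with the induced sets $U_v$ and with $T=\emptyset$, until the dimension is $3$. Let $W\to X$ be the result. No non-trivial twist of $W$ has an adelic point, and $W(\A)^{\Br}=\emptyset$. Thus $X(\A)^{f,\Br}=\emptyset$. On the other hand, $W$ has an adelic point in $\prod_vU_v$, and $\Br(W_0/H)\to\Br X_H$ is surjective by repeated use of Lemma \ref{lefschetz}. Hence $X_H(\A)^{\Br}\neq\emptyset$. If $H=G$, we can cut once more, by Proposition \ref{cutting}(iv).
\end{proof}

\begin{theorem}\label{thmB}
For every finite group $G\neq1$, there is a nice surface $X$ over $k$ such that $\pi_1(\ov X)\cong G$, $X(\A)^{\Br}\neq\emptyset$ and $X(k)=\emptyset$.
\end{theorem}

\begin{proof}
This is Proposition \ref{examples}(c) with $H=G$.
\end{proof}

\begin{theorem}\label{thmC}
Let $\cA$ and $\cB$ be classes of finite groups.
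\begin{itemize}
\item[(a)] If $\cB\subseteq\cA$, then $X(\A)^{\cA}\subseteq X(\A)^{\cB}$ for all nice $X$. Otherwise, there is a nice surface $X$ with $X(\A)^{\cA}\neq\emptyset$ and $X(\A)^{\cB}=\emptyset$.
\item[(b)] If $\cB\subseteq\cA^+$, then $X(\A)^{\cA,\Br}\subseteq X(\A)^{\cB}$ for all nice $X$. Otherwise, there is a nice threefold $X$ with $X(\A)^{\cA,\Br}\neq\emptyset$ and $X(\A)^{\cB}=\emptyset$.
\item[(c)] If $\cB\subseteq\cA$, then $X(\A)^{\cA,\Br}\subseteq X(\A)^{\cB,\Br}$ for all nice $X$. Otherwise, there is a nice threefold $X$ with $X(\A)^{\cA,\Br}\neq\emptyset$ and $X(\A)^{\cB,\Br}=\emptyset$.
\end{itemize}
\end{theorem}

\begin{proof}
The inclusions in (a) and (c) hold by definition, and the one in (b) follows from Lemma \ref{inclusion}. For the counterexamples, choose $G\in\cB$ outside $\cA$ in cases (a) and (c), and outside $\cA^+$ in case (b). Put $H:=G^{\cA}$. Then $H\neq1$, and $H$ is not abelian in case (b). Let $X$ be given by the corresponding part of Proposition \ref{examples}. Since $G\in\cB$, the set attached to $\cB$ is empty. Every homomorphism from $\pi_1(\ov X)\cong G$ to a group in $\cA$ is trivial on $\pi_1(\ov X_H)\cong H$. So the set attached to $\cA$ is non-empty by Lemma \ref{dominate}.
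\end{proof}

\noindent\textbf{Remark.} The fourth conceivable implication, from $X(\A)^{\cA}\neq\emptyset$ to $X(\A)^{\cB,\Br}\neq\emptyset$, fails for all $\cA$ and $\cB$, as the geometrically simply connected surface $Z$ shows. Thus the comparison is complete. For example, descent under groups of nilpotency class at most $c$, or of derived length at most $c$, becomes strictly stronger as an obstruction to the Hasse principle on surfaces each time $c$ increases.

\section{Appendix}
\subsection*{Uniform local constancy of Brauer classes}

Each Brauer class is locally constant on the points of a variety over a $p$-adic field. The proof of Proposition \ref{neighbourhood} requires one neighbourhood which works for all classes at once.

Let $K$ be a finite extension of $\Q_p$. We shall use two results from $p$-adic Hodge theory. First, the compactly supported $p$-adic \'etale cohomology of a variety over $K$ is a de Rham representation \cite{Ki}. Second, let $J$ be an abelian variety over $K$. If a class in $H^1(K,V_pJ)$ corresponds to an extension of $\Q_p$ by $V_pJ$ which is de Rham, then it lies in the $\Q_p$-span of the Kummer classes of points of $J(K)$ (\cite{BK}, Example 3.11).

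\begin{lemma}\label{constant}
Let $Q$ be a nice variety over $K$ of dimension at least $2$ with $H^1(Q,\cO_Q)=0$. Every $\beta\in H^2(Q,\Q_p(1))$ takes the same value in $H^2(K,\Q_p(1))$ at all points of $Q(K)$.
\end{lemma}

\begin{proof}
Let $x,y\in Q(K)$, and choose a nice curve $C\subseteq Q$ through both. Let $J$ be its Jacobian and let $j\colon U\to Q$ be its complement. Chern classes of line bundles vanish at every rational point. Subtracting a multiple of the hyperplane class, we may therefore assume that $\beta$ maps to zero in $H^2(\ov C,\Q_p(1))$. By the Hochschild--Serre sequence, $\beta|_C$ then defines an element
$$e\in H^1(K,V),\qquad V:=H^1(\ov C,\Q_p(1))=V_pJ,$$
which determines $\beta|_C$ up to a constant class.

Since $\ov C$ is connected and $H^1(\ov Q,\Q_p)=0$, we have $H^i_c(\ov U,\Q_p(1))=0$ for $i\leq1$, and $V$ embeds into $E:=H^2_c(\ov U,\Q_p(1))$. It follows that $H^1(K,E)$ embeds into $H^3(Q,j_!\Q_p(1))$. By functoriality of the spectral sequence, the image of $e$ in this last group is, up to sign, the boundary of $\beta|_C$. This boundary is zero, because $\beta|_C$ extends to $Q$. Hence $e$ maps to zero in $H^1(K,E)$, and so it comes from an invariant vector of $E/V$.

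The extension defined by $e$ is therefore split or a subrepresentation of $E$. In either case it is de Rham, so $e$ is a linear combination of Kummer classes. As $J(K)=\Pic^0C$, the class $\beta|_C$ is the sum of a constant class and a linear combination of Chern classes. Thus $\beta(x)=\beta(y)$.
\end{proof}

\begin{proposition}\label{local}
Let $Q$ be as in Lemma \ref{constant}, and let $b\in Q(K)$. There is an open neighbourhood of $b$ in $Q(K)$ on which all elements of $\Br Q$ are constant.
\end{proposition}

\begin{proof}
The $p$-primary part of $\Br Q$ is a quotient of $H^2(Q,\Q_p/\Z_p(1))$. The image of $H^2(Q,\Q_p(1))$ has finite index in this group, because $H^3(Q,\Z_p(1))$ is a finitely generated $\Z_p$-module. The classes in this image are constant on $Q(K)$ by Lemma \ref{constant}. Finitely many coset representatives are constant on a common neighbourhood of $b$.

For classes of order $m$ prime to $p$, the argument is standard (compare \cite{Bri}, Section 5). By N\'eron smoothening (\cite{BLR}, Chapter 3), there is a smooth $\cO_K$-scheme with generic fibre $Q$ on which $b$ extends to a section. Let $R$ be its henselian local ring at the reduction of $b$. The sections with the same reduction as $b$ form an open neighbourhood of $b$, independent of $m$, and all of them factor through $\Spec R$. By smooth base change, $H^2(R[1/p],\mu_m)=H^2(K,\mu_m)$. So every element of $(\Br Q)[m]$ is constant on this neighbourhood.
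\end{proof}

\end{document}
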